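\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage{mathptmx}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Natural}{\mathbb{N}}
\newcommand{\A}{{\cal A}}
\newcommand{\C}{{\cal C}}
\newcommand{\E}{{\cal E}}
\newcommand{\F}{{\cal F}}
\newcommand{\II}{{\cal I}}
\newcommand{\M}{{\cal M}}
\newcommand{\PP}{{\cal P}}
\newcommand{\T}{{\cal T}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\bsigma}{{\bar{\sigma}}}
\newcommand{\Var}{{\rm Var}}
\newcommand\qed{\hfill\hbox{\rlap{$\sqcap$}$\sqcup$}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Infinite-step replica symmetry breaking in the $K$-sat model.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The free energy of the random $K$-sat model is the limit of a nonincreasing sequence of M\'ezard--Parisi bounds, indexed by the number of steps of replica symmetry breaking. We prove that, for every $K\geq 2$ and at every positive temperature, this sequence is strictly decreasing once the connectivity is large enough, so that no solution with finitely many steps is exact. For $K=2$ we show, at all connectivities and positive temperatures, that the model is either replica symmetric or needs infinitely many steps. The main tool is an expansion with positive coefficients for the contribution of one cavity spin, valid for any number of steps.
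\end{abstract}
\vspace{0.5cm}

\section{Introduction}

At high temperature, or at small connectivity, the free energy of the random $K$-sat model is given by the replica symmetric formula, by the work of Talagrand \cite{TKsat, SG2} and Panchenko \cite{PRS}. For general parameters, M\'ezard and Parisi \cite{MP} proposed a hierarchy of formulas with $r=1,2,\ldots$ steps of replica symmetry breaking. Each of them is an upper bound \cite{FL, PT, SG2}, and it was recently proved that their infimum is the free energy \cite{PMP} (see also \cite{OAI}). This leaves the question of how much of the hierarchy is needed. Replica symmetry is known to fail near the satisfiability threshold for large $K$ \cite{CMR}, and one step suffices to locate the threshold \cite{DSS, AV}. At large connectivity, on the other hand, physicists have long predicted a phase of the type discovered by Gardner \cite{Gardner}, in which no finite number of steps is enough \cite{CLP, MR, MPR}. In this paper we prove this prediction for every $K$ and at every positive temperature.

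Fix an integer $K\geq 2$, a connectivity $\alpha>0$ and an inverse temperature $\beta>0$. The number of clauses violated by $\sigma\in\{-1,1\}^N$ is
$$
H_N(\sigma)=\sum_{k\leq \pi(\alpha N)}\prod_{j\leq K}\frac{1+J_{j,k}\sigma_{i_{j,k}}}{2},
$$
where $\pi(\alpha N)$ is Poisson with mean $\alpha N$, the signs $J_{j,k}$ are symmetric, the indices $i_{j,k}$ are uniform on $\{1,\ldots,N\}$, and all of these are independent. We write
$$
F=\lim_{N\to\infty}\frac1N\,\e\log\sum_{\sigma}e^{-\beta H_N(\sigma)},\qquad b=1-e^{-\beta}.
$$

To define the bound with $r\geq 0$ steps, take a sequence $m=(m_1,\ldots,m_r)$ with
$$
0=m_0\leq m_1\leq\ldots\leq m_r\leq m_{r+1}=1
$$
and a measurable function $\bsigma:[0,1]^{r+1}\to[-1,1]$. The pair $(m,\bsigma)$ is called a \emph{trial}, and
\begin{equation}
x=\frac{1+J\bsigma(\omega_0,\ldots,\omega_r)}{2}
\label{input}
\end{equation}
is its \emph{input}. Here $J$ is a symmetric sign and the coordinates $\omega_j$ are i.i.d. uniform on $[0,1]$. We will use many independent copies of $x$. Let $\F_j$ be the $\sigma$-algebra generated by the coordinates $\omega_0,\ldots,\omega_j$ of all the copies, together with all signs and Poisson variables. For an $\F_r$-measurable $X$, set
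\begin{equation}
X_r=X,\qquad X_{j-1}=\frac{1}{m_j}\log \e\bigl(e^{m_jX_j}\,\big|\,\F_{j-1}\bigr),\qquad \T X=\e X_0,
\label{rec}
\end{equation}
with $X_{j-1}=\e(X_j|\F_{j-1})$ if $m_j=0$. Let $D$ be Poisson with mean $\alpha K$, let $(J_a)$ be symmetric signs, and let $(z_a)$ be copies of the product $z=x_1\cdots x_{K-1}$ of $K-1$ inputs, all independent. Define
\begin{equation}
X(z)=\log\sum_{\sigma=\pm1}\ \prod_{a\leq D:\,J_a=\sigma}(1-bz_a)
\label{site}
\end{equation}
and
\begin{equation}
\PP(m,\bsigma)=\T X(z)-\alpha(K-1)\,\T\log(1-bx_1\cdots x_K).
\label{MPfun}
\end{equation}
We call the two terms the site term and the clause term. Let $\PP_r$ be the infimum of (\ref{MPfun}) over all trials with $r$ steps. Then $\PP_0$ is the replica symmetric formula of \cite{PRS}, $\PP_{r+1}\leq \PP_r$, and the M\'ezard--Parisi formula says that, for all $K\geq 2$ and $\alpha,\beta>0$,
\begin{equation}
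F=\inf_{r\geq 0}\PP_r.
\label{MPformula}
\end{equation}
See \cite{PMP} and Theorem 2.1 in \cite{Pthr}. (The coordinate $\omega_0$ is absent there, but it is recovered when the first parameter tends to zero.) Our main result is the following.

\begin{theorem}\label{Th1}
For every $K\geq 2$ and $\beta_0>0$ there exists $L=L(K,\beta_0)$ such that, if
\begin{equation}
\beta\leq\beta_0 \quad\mbox{and}\quad \alpha\beta^2\geq L,
\label{region}
\end{equation}
then $\PP_0>\PP_1>\PP_2>\cdots$. In particular, $F<\PP_r$ for all $r\geq 0$.
\end{theorem}
The point is that $L$ does not depend on $r$. In the language of \cite{PRS}, where $F$ is written as the infimum of a cavity functional over asymptotic Gibbs measures, no measure generated by a trial with finitely many steps attains that infimum. For $K=2$ we need no assumption on the parameters.

\begin{theorem}\label{Th2}
Let $K=2$, $\alpha,\beta>0$ and $r\geq 1$. If $\PP_r<\PP_{r-1}$ then $\PP_{r+1}<\PP_r$. Hence, either $F=\PP_0$ or $F<\PP_r$ for all $r\geq 0$.
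\end{theorem}

For fully connected models, infinitely many steps were shown to be necessary at zero temperature by Auffinger, Chen and Zeng \cite{ACZ}. The support of the Parisi measure at positive temperature was determined by Lopatto \cite{Lop} for the Sherrington--Kirkpatrick model and by Zhou \cite{Zhou} for the pure $p$-spin models. As $\alpha\to\infty$, the $K$-sat model is approximated by a mixed $p$-spin model at inverse temperature proportional to $\beta\sqrt{\alpha}$ \cite{Plarge}, which explains the form of (\ref{region}). Such an approximation does not give Theorem \ref{Th1}, because for fixed $\alpha$ its error does not vanish, while $\PP_r-F\to0$. We will work directly with the diluted model. Our results concern the variational problem (\ref{MPformula}) at positive temperature; we do not treat $\beta=\infty$, and we do not determine the support of the overlap distribution.

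Here is the idea of the proof. Suppose that an optimal trial with $r$ steps cannot be improved by one more step, and lower $m_r$ slightly for a fraction $s$ of the clauses in (\ref{site}). The first order change of the functional has the form $C(s)-S(s)$, with $C$ coming from the clause term and $S$ from the site term. It is nonnegative and has double zeros at $s=0$ and $s=1$, so the fourth derivative of $C$ must dominate that of $S$ on average. We will show that $S$ is, up to an affine function, a positive mixture of exponentials. When $K=2$, the function $C$ is quadratic and this is already a contradiction. In general, it forces $m_r^2\alpha\beta^2$ to be bounded. A trial with so small a parameter $m_r$ has negative entropy, the defect first noticed for the replica symmetric solution in \cite{SK}.

Several ingredients have earlier counterparts. Gaps in the support of the Parisi measure are excluded in \cite{Lop} by comparing the optimality conditions with the sign of a higher derivative. The extension of the functional in Section \ref{SecCav}, with its exponent $K/(K-1)$, is a hierarchical version of the functional of Achlioptas and Vorobyev \cite{AV}, who also use monotonicity under a cavity update. Relatives of the concavity in Lemma \ref{LemConc} appear for symmetric binary channels in \cite{KYMP} and for Gaussian fields in \cite{CIM}.

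Section \ref{SecTrials} collects standard facts about trials. The positive expansion is proved in Section \ref{SecPos}, and in Section \ref{SecCav} we derive from it the cavity equations for an optimal trial. The variation that adds one level is described in Section \ref{SecAdd} and applied in Section \ref{SecLast}, where we prove Theorem \ref{Th2}. The proof of Theorem \ref{Th1} is completed in Section \ref{SecProof}.

\section{Hierarchical trials}\label{SecTrials}

The map $X\mapsto X_j$ in (\ref{rec}) is monotone and convex, is nondecreasing in each parameter, and commutes with adding $\F_j$-measurable variables. It is additive over terms that depend on different copies of the coordinates. Set
$$
W_j=e^{m_j(X_j-X_{j-1})},\qquad W=W_1\cdots W_r,
$$
so that $\e(W_j|\F_{j-1})=1$. The chain rule and summation by parts give
\begin{equation}
\frac{d}{dy}(X+yX')_0\Big|_{y=0}=\e(WX'|\F_0),\qquad
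\log W=\sum_{j=0}^{r-1}(m_{j+1}-m_j)(X-X_j).
\label{W}
\end{equation}
We say that $m$ is \emph{strict} if $0<m_1<\ldots<m_r<1$. This includes the case $r=0$.

\begin{lemma}\label{LemMin}
The infimum $\PP_r$ is attained. If $r\geq1$ and $\PP_r<\PP_{r-1}$ then, for every minimizer, $m$ is strict and $\e\,\Var(z|\F_{r-1})>0$.
\end{lemma}
\textbf{Proof.} Let $\M_0=[-1,1]$ and let $\M_{j+1}$ be the compact space of probability measures on $\M_j$. Taking successive conditional laws of $\bsigma$, we attach to each input an $\F_j$-measurable element of $\M_{r-j}$, and to $\bsigma$ an element of $\M_{r+1}$. Every element of $\M_{r+1}$ arises in this way. Given $D$ and the signs, downward induction shows that $X_j$ is a continuous function of $m$ and of the elements of $\M_{r-j}$ attached to the inputs. Since $|X_j|\leq \log2+\beta D$, the site term is continuous on a compact space. The same holds for the clause term, so the infimum is attained.

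If $m_j=m_{j+1}$ for some $0\leq j<r$, the levels $j$ and $j+1$ can be merged. If $m_r=1$, we can replace $\bsigma$ by its average over $\omega_r$, because $e^{X(z)}$ and $1-bx_1\cdots x_K$ are affine in each input. Finally, if
$$
\e\,\Var(z|\F_{r-1})=(\e x^2)^{K-1}-\bigl(\e\,\e(x|\F_{r-1})^2\bigr)^{K-1}
$$
vanishes, then $\bsigma$ does not depend on $\omega_r$. In each case $\PP_r=\PP_{r-1}$.
\qed

\medskip
A \emph{message} is any measurable function $z:[0,1]^{r+1}\to[0,1]$. Inputs and their products are messages, after we encode all the randomness of each level in one coordinate. The variable $X=X(z)$ in (\ref{site}) makes sense for any message, and from now on $W_j$ and $W$ refer to this variable. Let
$$
\xi=e^{-X}\prod_{a:\,J_a=1}(1-bz_a)
$$
be the probability that the cavity spin equals $1$. Generate the coordinates level by level, using at level $j\geq1$ the conditional density $W_j$. Each of these steps can be realized by one uniform variable, which expresses $2\xi-1$ as a function $\tilde{\sigma}$ on $[0,1]^{r+1}$. We call $(m,\tilde\sigma)$ the \emph{cavity trial} of $(m,z)$ and denote its input by $\tilde{x}$.

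Next we recall some properties of the Ruelle probability cascades; see \cite{BS} and Chapters 2 and 4 in \cite{SKbook}. Let $m$ be strict and let $(v_\gamma)_{\gamma\in\Natural^r}$ be the cascade with these parameters. For each copy of a message, place independent uniform variables at the vertices of the tree with leaves $\Natural^r$, and use a superscript $\gamma$ for evaluation along the path from the root to $\gamma$. Then $\T X=\e\log\sum_\gamma v_\gamma e^{X^\gamma}$. The \emph{shape} of $n$ leaves is the array $\tau=(\gamma^i\wedge\gamma^{i'})_{i,i'\leq n}$ of the depths of their last common ancestors, and the moment
$$
Q_\tau(z)=\e\prod_{i\leq n}z^{\gamma^i}
$$
depends on the leaves only through $\tau$. We write $\e_n$ for the expectation over the shape of $n$ leaves sampled from $(v_\gamma)$. Each of the finitely many shapes has positive probability, and
\begin{equation}
\p(\gamma^1\wedge\gamma^2=j)=m_{j+1}-m_j,\qquad 0\leq j\leq r.
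\label{pair}
\end{equation}
Expanding the logarithm, we get
\begin{equation}
-\T\log(1-bx_1\cdots x_K)=\sum_{n\geq1}\frac{b^n}{n}\,\e_nQ_\tau(x)^K.
\label{clause}
\end{equation}
The invariance property of the cascades states that, after a relabeling of the tree, the normalized weights proportional to $v_\gamma e^{X^\gamma}$ again form a cascade with parameters $m$, while the coordinates are independent of these weights and are generated with the densities $W_j$. An additional clause with message $z'$ multiplies $e^X$ by $1-bz'\xi$ or $1-bz'(1-\xi)$, according to its sign. By invariance, it changes $\T X$ by $-\sum_{n\geq 1} n^{-1}b^n\,\e_nQ_\tau(z')Q_\tau(\tilde x)$.

Given two messages $z^0,z^1$ and $s\in[0,1]$, let $z_s$ be the following mixture. Each clause $a$ receives an independent \emph{type} $t_a\in\{0,1\}$ with $\p(t_a=1)=s$, included in $\F_0$, and uses the message $z^{t_a}$. Thus $Q_\tau(z_s)=(1-s)Q_\tau(z^0)+sQ_\tau(z^1)$. The numbers of clauses of the two types are independent Poisson variables, so
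\begin{equation}
\frac{d}{ds}\T X(z_s)=-\alpha K\sum_{n\geq1}\frac{b^n}{n}\,\e_n\bigl(Q_\tau(z^1)-Q_\tau(z^0)\bigr)Q_\tau(\tilde x_s),
\label{deriv}
\end{equation}
where $\tilde x_s$ is the input of the cavity trial of $(m,z_s)$.

\section{Positivity of the site term}\label{SecPos}

We will need a few positive definite functions on $\Reals$. For $0<\delta<1$, let
$$
g_\delta(y)=2\cosh(\delta y)-(2\cosh y)^\delta,\qquad
\eta(y)=2\cosh y\,\log(2\cosh y)-2y\sinh y.
$$
\begin{lemma}\label{LemPD}
The functions $g_\delta$, $\eta$ and $(2\cosh y)^{-u}$, $u>0$, are positive definite.
\end{lemma}
\textbf{Proof.} For real $\psi\in L^2(\Reals)$, the function $y\mapsto\int\psi(v+y)\psi(v-y)\,dv$ is positive definite. The choice $\psi(v)=\exp(uv/2-e^v)$ gives a positive multiple of $(2\cosh y)^{-u}$. Since $w^\delta$ is a positive multiple of $\int(1-\exp(-we^v))e^{-\delta v}dv$, the choice $\psi(v)=(1-\exp(-e^v))e^{-\delta v/2}$ gives a positive multiple of $g_\delta$. Finally, $\eta=\lim_{\delta\uparrow1}g_\delta/(1-\delta)$.
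\qed

\medskip
\noindent
We will also use the classical formula
\begin{equation}
\log\cosh y=\int_0^\infty(1-\cos ky)\,\nu(dk),\qquad \nu(dk)=\frac{dk}{k\sinh(\pi k/2)}\leq\frac{dk}{k^2}.
\label{Levy}
\end{equation}

Fix a strict $m$ and two messages $z^0,z^1$. We regard $X=X(z_s)$ as a function of $D$ and of the data $(J_a,t_a,\omega^a)$ of the clauses. This function does not depend on $s$, which enters only through the law of the types. Let $\theta_{a,j}\in[-\beta,0]$ be obtained from $\theta_a=\log(1-bz_a)$ by the recursion (\ref{rec}), and set
$$
Y_j^{\pm}=\sum_{a:\,J_a=\pm1}\theta_{a,j},\qquad h_j=\frac{Y_j^+-Y_j^-}{2},\qquad U_j=X_j-\frac{Y_j^++Y_j^-}{2}.
$$
With $h=h_r$, we have $U_r=\log(2\cosh h)$ and $\xi(1-\xi)=(2\cosh h)^{-2}$. For $1\leq j\leq r$, define
$$
\Gamma_{a,j}=\exp\frac{m_j(\theta_{a,j}-\theta_{a,j-1})}{2},\qquad
\A_jf=\e\Bigl(f\prod_{a\leq D}\Gamma_{a,j}\,\Big|\,\F_{j-1}\Bigr).
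$$
Then $\e(\Gamma_{a,j}^2|\F_{j-1})=1$, and the recursions for $X$ and $Y^\pm$ become
\begin{equation}
\A_je^{m_jU_j}=e^{m_jU_{j-1}},\qquad \A_je^{\pm m_jh_j}=e^{\pm m_jh_{j-1}}.
\label{Aj}
\end{equation}

A \emph{character} of level $j$ is a product $\prod_{a\leq D}\chi(J_a,t_a,\omega_0^a,\ldots,\omega_j^a)$, where $\chi$ is a complex measurable function such that
\begin{equation}
|\chi|\leq1,\qquad \chi(-J,\,\cdot\,)=\overline{\chi(J,\,\cdot\,)}.
\label{char}
\end{equation}
Let $\C_j$ be the set of integrals of measurable families of such characters against finite positive measures. The total mass of the measure equals the value of the integral at $D=0$. We call it the \emph{mass} of the function, and it bounds the absolute value of the function. The set $\C_j$ is closed under products, and under sums with positive coefficients and finite total mass. By Bochner's theorem, it contains every continuous positive definite function of $h_j=\frac12\sum_aJ_a\theta_{a,j}$. The operator $\A_j$ acts on a character one clause at a time and preserves (\ref{char}), so it maps $\C_j$ into $\C_{j-1}$.

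\begin{lemma}\label{LemExp}
For $0\leq j\leq r$, there exists $R_j\in\C_j$ of mass less than $1$ such that
\begin{equation}
e^{m_{j+1}U_j}=c_j-R_j,\quad\mbox{where}\quad c_j=2\cosh(m_{j+1}h_j).
\label{cR}
\end{equation}
Moreover, $e^{-uU_j}\in\C_j$ for all $u>0$.
\end{lemma}
\textbf{Proof.} If (\ref{cR}) holds then, setting $D=0$, we see that the mass of $R_j$ is $2-2^{m_{j+1}}<1$. For $j=r$, take $R_r=0$. Suppose that (\ref{cR}) holds for some $j\geq1$ and let $\delta=m_j/m_{j+1}\in(0,1)$. The binomial series gives
$$
e^{m_jU_j}=(c_j-R_j)^\delta=2\cosh(m_jh_j)-\Bigl(g_\delta(m_{j+1}h_j)+\sum_{n\geq1}\Bigl|\binom{\delta}{n}\Bigr|R_j^n\,c_j^{\delta-n}\Bigr).
$$
The masses of the terms decay geometrically so, by Lemma \ref{LemPD}, the expression in parentheses is in $\C_j$. Applying $\A_j$ and using (\ref{Aj}), we get (\ref{cR}) for $j-1$. For the last claim, note that for $u>0$ the binomial series of $(c_j-R_j)^{-u}$ is a positive combination of the terms $R_j^nc_j^{-u-n}$.
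\qed

\medskip
Suppose that $\chi$ satisfies the symmetry in (\ref{char}) and $\e|\chi(J,t,\omega)|\leq1$ for $t=0,1$. Because the sign $J$ is symmetric, the numbers $\chi_t=\e\chi(J,t,\omega)$ are \emph{real}, and
\begin{equation}
\e\prod_{a\leq D}\chi(J_a,t_a,\omega^a)=e^{\alpha K(\chi_0-1)}e^{\lambda s}\in(0,1],\qquad \lambda=\alpha K(\chi_1-\chi_0).
\label{Poisson}
\end{equation}
Let $\E$ be the set of functions $s\mapsto\int e^{\lambda s}\mu(d\lambda)$ on $[0,1]$, where $\mu$ is a finite positive measure with bounded support. By (\ref{Poisson}), the expectation of any element of $\C_0$ belongs to $\E$.

\begin{lemma}\label{LemConc}
The function $s\mapsto\T X(z_s)$ is concave.
\end{lemma}
\textbf{Proof.} The expectation of $Y_0^++Y_0^-$ is affine in $s$. By (\ref{cR}) and (\ref{Levy}),
$$
m_1U_0=\log2+\int_0^\infty\bigl(1-\cos(km_1h_0)\bigr)\,\nu(dk)-\sum_{n\geq1}\frac{R_0^n}{nc_0^n}.
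$$
The cosine and the last sum are in $\C_0$, so their expectations are convex in $s$.
\qed

\section{Cavity equations}\label{SecCav}

Let $\kappa=K/(K-1)$. For a strict $m$ and an arbitrary message $z$, define
$$
\PP^*(m,z)=\T X(z)+\alpha(K-1)\sum_{n\geq1}\frac{b^n}{n}\,\e_nQ_\tau(z)^\kappa.
$$
If $z=x_1\cdots x_{K-1}$ comes from a trial then $Q_\tau(z)=Q_\tau(x)^{K-1}$ and, by (\ref{clause}), $\PP^*(m,z)=\PP(m,\bsigma)$. The advantage of $\PP^*$ is that we may mix messages freely without going below $\PP_r$.

\begin{lemma}\label{LemCav}
For any strict $m$ with $r$ steps and any message $z$, we have $\PP^*(m,z)\geq\PP_r$. If equality holds then, for all shapes $\tau$,
\begin{equation}
Q_\tau(z)=Q_\tau(\tilde x)^{K-1}.
\label{cavity}
\end{equation}
\end{lemma}
\textbf{Proof.} Write $Q=Q_\tau(z)$ and $\tilde Q=Q_\tau(\tilde x)$. Take $z^0=z$ and $z^1=\tilde x_1\cdots\tilde x_{K-1}$. By Lemma \ref{LemConc} and (\ref{deriv}),
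$$
\T X(z^1)\leq\T X(z)-\alpha K\sum_{n\geq1}\frac{b^n}{n}\,\e_n(\tilde Q^{K-1}-Q)\tilde Q.
$$
Adding the clause term of the cavity trial,
$$
\PP_r\leq\PP(m,\tilde\sigma)\leq\T X(z)+\alpha\sum_{n\geq1}\frac{b^n}{n}\,\e_n(KQ\tilde Q-\tilde Q^K).
$$
By Young's inequality, $KQ\tilde Q-\tilde Q^K\leq(K-1)Q^\kappa$, with equality only if $Q=\tilde Q^{K-1}$.
\qed

\medskip
Let us call $r$ \emph{terminal} if $\PP_{r+1}=\PP_r$ and either $r=0$ or $\PP_r<\PP_{r-1}$. The smallest $r$ with $\PP_{r+1}=\PP_r$, if there is one, is terminal. Thus, Theorem \ref{Th1} says that no $r$ is terminal under (\ref{region}), and Theorem \ref{Th2} says that no $r\geq1$ is terminal when $K=2$. \emph{For the rest of the paper we suppose that $r$ is terminal}, and we fix a minimizing trial $(m,\bsigma)$ and its message $z=x_1\cdots x_{K-1}$. By Lemmas \ref{LemMin} and \ref{LemCav}, $m$ is strict and (\ref{cavity}) holds.

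We set $A=\alpha\beta^2$. The letter $L$ denotes a constant that depends only on $K$ and $\beta_0$ and may change from one occurrence to the next. ``Under (\ref{region})'' means that $\beta\leq\beta_0$ and that $A\geq1$ exceeds a large enough constant of this kind. In that case $\beta/L\leq b\leq\beta$. When $K\geq 3$, the derivatives of $Q^\kappa$ blow up at zero, so we need a lower bound on the moments. Fix $\rho=\rho(K,\beta_0)\in(0,1)$ such that $\rho^{4K}\geq1-e^{-\beta_0}$, and let $\bar z=\e(z|\F_0)$.

\begin{lemma}\label{LemLow}
Under (\ref{region}), $\e\bar z^n\geq\rho^{Kn}/L$ for all $n\geq1$.
\end{lemma}
\textbf{Proof.} Let $\bar\xi=\e(W\xi|\F_0)$, which has the same law as $1-\bar\xi$. For the shape in which all $n$ paths separate at the root, (\ref{cavity}) reads $\e\bar z^n=(\e\bar\xi^n)^{K-1}$. It is therefore enough to show that $\p(\bar\xi\geq\rho)\geq1/L$.

Condition on $\F_0$ and let $\varphi(y)$ be the value at level $0$ of the recursion (\ref{rec}) started from $\log(e^{Y_r^+}+e^{Y_r^-+y})$. This function is convex, $\varphi(0)\geq Y_0^+$ and, by (\ref{W}), $\varphi'(0)=1-\bar\xi$. To bound it from above, let $m_*=A^{-1/2}$, raise each $m_j$ to $\max(m_j,m_*)$, and mark the new recursion by a star. Using at each level that $(u+v)^\delta\leq u^\delta+v^\delta$ for $0<\delta\leq1$, we obtain
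$$
\varphi(y)\leq\max\bigl(Y_0^{+*},\,Y_0^{-*}+y\bigr)+\frac{\log2}{m_*}.
$$
If $j\leq r$ is the last index with $m_j<m_*$ then, by Hoeffding's lemma and Jensen's inequality,
$$
\theta_{a,0}^*=\frac{1}{m_*}\log\e\bigl(e^{m_*\theta_{a,j}}\big|\F_0\bigr)\leq\e(\theta_{a,j}|\F_0)+\frac{m_*\beta^2}{8}\leq\theta_{a,0}+\frac{m_*\beta^2}{8}.
$$
Taking $y=2h_0=Y_0^+-Y_0^-$, we conclude that, on the event $D\leq2\alpha K$,
$$
2h_0(1-\bar\xi)\leq\varphi(2h_0)-\varphi(0)\leq\frac{m_*\beta^2D}{8}+\frac{\log2}{m_*}\leq K\sqrt A.
$$
The variable $2h_0=\sum_aJ_a\theta_{a,0}$ is symmetric and compound Poisson, with jumps bounded by $\beta_0$. Since $\theta_{a,0}\leq\log(1-b\bar z_a)\leq-b\bar z_a$ and $\e\bar z=2^{1-K}$, its variance is at least $A/L$. By the Berry--Esseen theorem, $\p(2h_0\geq K\sqrt A/(1-\rho))\geq1/L$ for large $A$. On the other hand, $\p(D>2\alpha K)\leq1/(\alpha K)\leq\beta_0^2/A$, and the claim follows.
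\qed

\section{Adding one level}\label{SecAdd}

We will split a level $\ell$ in two, where either $\ell=r\geq1$ or $\ell=r+1$. For small $\eps>0$, let $m^\eps$ be the strict sequence with $r+1$ steps obtained by inserting $m_\ell-\eps$ between $m_{\ell-1}$ and $m_\ell$. Define two messages on $[0,1]^{r+2}$ by
$$
\begin{array}{lll}
z^0=z(\omega_0,\ldots,\omega_{r-1},\omega_{r+1}),\quad & z^1=z(\omega_0,\ldots,\omega_{r-1},\omega_r),\quad & \mbox{if }\ \ell=r,\\[1mm]
z^0=z(\omega_0,\ldots,\omega_r), & z^1={\bf 1}(\omega_{r+1}\leq z^0), & \mbox{if }\ \ell=r+1.
\end{array}
$$
In both cases the new level has index $\ell$ and $z^0$ does not depend on it, so $\PP^*(m^\eps,z^0)=\PP_r$. Write
$$
G_\eps(s)=\frac{\PP^*(m^\eps,z_s)-\PP_r}{\eps}=C_\eps(s)-S_\eps(s),
$$
where, with $\T$ and $\e_n$ corresponding to $m^\eps$,
$$
C_\eps(s)=\frac{\alpha(K-1)}{\eps}\sum_{n\geq1}\frac{b^n}{n}\,\e_n\bigl(Q_\tau(z_s)^\kappa-Q_\tau(z^0)^\kappa\bigr),\qquad
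S_\eps(s)=\frac{\T X(z^0)-\T X(z_s)}{\eps}.
$$

When $\ell=r+1$, it helps to view the original trial as having one more level, with parameter $m_{r+1}=1$, at which $z$ is replaced by $\hat z={\bf 1}(\omega_{r+1}\leq z)$. This defines $X_{r+1}$ and $W_{r+1}$ and leaves $X_0,\ldots,X_r$ unchanged, because $e^X$ is affine in each message. When $\ell=r$, we set $\hat z=z$. In either case, a clause of type $1$ has its coordinate of level $\ell$ averaged with the parameter $m_\ell-\eps$, and a clause of type $0$ with the parameter $m_\ell$. Let
$$
\Delta=\e\,\Var(\hat z|\F_{\ell-1}).
$$
We claim that, for a shape $\tau$ of $n$ leaves,
\begin{equation}
|Q_\tau(z^1)-Q_\tau(z^0)|\leq n^2\Delta\,{\bf 1}(\tau\in\Omega_n),\qquad \p(\tau\in\Omega_n)\leq n^2\eps,
\label{dQ}
\end{equation}
where $\Omega_n$ is the set of shapes with $\gamma^i\wedge\gamma^{i'}=\ell$ for some $i\neq i'$. Outside of $\Omega_n$ the two moments coincide, and the probability of $\Omega_n$ is bounded by (\ref{pair}). For numbers $y_i,\bar y_i\in[0,1]$, the product $\prod_iy_i$ differs from its linear approximation at $(\bar y_i)$ by at most $\sum_{i<i'}|y_i-\bar y_i||y_{i'}-\bar y_{i'}|$. Apply this to the values of $z^0$ or $z^1$ at the $n$ leaves, with $\bar y_i$ their conditional expectations given the levels up to $\ell-1$. It shows that both moments are within $\binom n2\Delta$ of the same number $\e\prod_i\bar y_i$, which proves (\ref{dQ}).

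Let $B=\{a\leq D:t_a=1\}$, and let $\F_B$ be generated by $\F_{\ell-1}$ and $(\omega_\ell^a)_{a\in B}$. In terms of the original trial, define
\begin{equation}
W_B=\e(W_\ell|\F_B),\qquad S(s)=\frac{1}{m_\ell^2}\,\e\,W_1\cdots W_{\ell-1}W_B\log W_B.
\label{S}
\end{equation}

\begin{lemma}\label{LemG}
We have $G_\eps\geq0$ and $G_\eps(0)=G_\eps'(0)=0$. As $\eps\downarrow0$, $S_\eps\to S$ in $C^1[0,1]$ and, if $\ell=r$, also $G_\eps(1)\to0$ and $G_\eps'(1)\to0$.
\end{lemma}
\textbf{Proof.} Since $\PP_{r+1}=\PP_r$, Lemma \ref{LemCav} shows that $G_\eps\geq0$ and that $(m^\eps,z^0)$ satisfies (\ref{cavity}). By (\ref{deriv}),
\begin{equation}
G_\eps'(s)=\frac{\alpha K}{\eps}\sum_{n\geq1}\frac{b^n}{n}\,\e_n\bigl(Q_\tau(z^1)-Q_\tau(z^0)\bigr)\bigl(Q_\tau(z_s)^{1/(K-1)}-Q_\tau(\tilde x_s)\bigr),
\label{Gprime}
\end{equation}
so $G_\eps'(0)=0$. If $\ell=r$ then $z^1$ does not depend on the last level, and $(m^\eps,z^1)$ is just the original trial with $m_r$ replaced by $m_r-\eps$. The functional $\PP$ is differentiable in $m_r$ and has an interior minimum there, so $G_\eps(1)\to0$. At $s=1$, the last factor in (\ref{Gprime}) tends to zero for each shape, by continuity in $m_r$ and (\ref{cavity}). By (\ref{dQ}) and dominated convergence, $G_\eps'(1)\to0$.

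Next, the recursion for $X(z_s)$ with parameters $m^\eps$ gives at level $\ell-1$ the value
$$
X_{\ell-1}+\frac{1}{m_\ell-\eps}\log\e\bigl(W_B^{1-\eps/m_\ell}\big|\F_{\ell-1}\bigr).
$$
Its derivative in $\eps$ at zero is $-m_\ell^{-2}\e(W_B\log W_B|\F_{\ell-1})$. Since $|\log W_B|\leq m_\ell\beta D$, the derivative is bounded by $(\beta D)^2$ for all small $\eps$. Together with (\ref{W}), this gives the convergence conditionally on $D$ and $B$. The probabilities $s^{|B|}(1-s)^{D-|B|}$ have derivatives whose absolute values add up to at most $2D$, so the convergence holds in $C^1[0,1]$.
\qed

\begin{lemma}\label{LemC}
If $K=2$ then $C_\eps$ is quadratic and $C_\eps''\geq\alpha b^2\Delta^2/2$. For any $K\geq 2$, under (\ref{region}),
$$
A\Delta^2/L\leq C_\eps''\leq LA\Delta^2,\qquad C_\eps^{(4)}\leq LA\Delta^4.
$$
\end{lemma}
\textbf{Proof.} Every term of $C_\eps$ is convex in $s$, and quadratic if $K=2$. For $n=2$, the shape $\gamma^1\wedge\gamma^2=\ell$ has probability $\eps$ and satisfies $Q_\tau(z^1)-Q_\tau(z^0)=\Delta$. Since $Q_\tau(z_s)^{\kappa-2}\geq1$ and $(K-1)\kappa(\kappa-1)\geq1$, it contributes at least $\alpha b^2\Delta^2/2$ to $C_\eps''$.

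Jensen's inequality, applied from the leaves to the root, gives $Q_\tau(z^t)\geq\e\bar z^n$ for $t=0,1$. By Lemma \ref{LemLow}, $Q_\tau(z_s)^{\kappa-j}\leq L\rho^{-3Kn}$ for $j\leq4$. Using (\ref{dQ}), for $1\leq j\leq 4$,
$$
|C_\eps^{(j)}|\leq L\alpha\Delta^j\sum_{n\geq2}b^n n^{9}\rho^{-3Kn}\leq L\alpha b^2\Delta^j,
$$
because $b\rho^{-3K}\leq\rho^K<1$. This also justifies differentiating term by term.
\qed

\medskip
We first use the case $\ell=r+1$. The resulting inequality expresses the positivity of entropy, and it shows that
$$
p=\e\, W\xi(1-\xi)=\e\, W(2\cosh h)^{-2}
$$
is small. As before, $W=W_1\cdots W_r$.

\begin{lemma}\label{LemEnt}
Under (\ref{region}), $p\leq LA^{-2/3}$.
\end{lemma}
\textbf{Proof.} Let $\ell=r+1$. By (\ref{cavity}) for two equal leaves, $\Delta=\e z(1-z)=2^{1-K}-(1/2-p)^{K-1}$. Since $p\leq 1/4$, this gives $p/L\leq\Delta\leq Lp$.

Condition on $\F_r$. With $N_a=(1-b\hat z_a)/(1-bz_a)$, we have
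$$
W_B=\xi\prod_{a\in B:\,J_a=1}N_a+(1-\xi)\prod_{a\in B:\,J_a=-1}N_a.
$$
This is the density of $(\hat z_a)_{a\in B}$ in the following experiment. Draw a spin $\sigma$ with $\p(\sigma=1)=\xi$. Given $\sigma$, draw independent Bernoulli variables $\hat z_a$, with mean $z_a$ if $J_a\neq\sigma$ and mean $z_a'=(1-b)z_a/(1-bz_a)$ if $J_a=\sigma$. If $\II_B$ is the mutual information between $\sigma$ and $(\hat z_a)_{a\in B}$, then
$$
\e(W_B\log W_B|\F_r)=\sum_{a\in B}\p(\sigma=J_a|\F_r)\,\e(N_a\log N_a|\F_r)-\II_B.
$$
Therefore, $S(s)$ is a linear function minus $\II(s)=\e W\II_B$. The mutual information is at most the entropy of $\sigma$, which is at most $2\sqrt{\xi(1-\xi)}$, so $\II(s)\leq2\sqrt p$.

We now bound $\II'(0)=\e W\sum_{a\leq D}\II_{\{a\}}$ from below. The binary entropy has second derivative $-1/(y(1-y))$. On $[z_a',z_a]$ we have $y(1-y)\leq e^\beta z_a(1-z_a)$, while $z_a-z_a'\geq bz_a(1-z_a)$. Hence,
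$$
\II_{\{a\}}\geq\frac12e^{-\beta}b^2\,\xi(1-\xi)\,z_a(1-z_a).
$$
Removing the clause $a$ raises each $X_j$ by an amount in $[0,\beta]$ so, by (\ref{W}), it changes $W$ by a factor at most $e^\beta$. The same is true of $\xi(1-\xi)$. After this removal the weight no longer depends on the clause $a$ and, since $D$ is Poisson,
$$
\II'(0)\geq\frac12e^{-3\beta}\alpha Kb^2p\Delta\geq Ap^2/L.
$$
By Lemmas \ref{LemG} and \ref{LemC}, $S_\eps(s)-sS_\eps'(0)\leq C_\eps(s)-sC_\eps'(0)\leq LAp^2s^2$. In the limit,
$$
s\II'(0)-\II(s)\leq LAp^2s^2.
$$
Taking $s$ to be a small constant, we get $Ap^2\leq L\sqrt p$.
\qed

\section{Inside the last level}\label{SecLast}

In this section $\ell=r\geq1$, and we write $m$ for the single parameter $m_r$. By Lemma \ref{LemMin}, $\Delta>0$. For $f\in C^1[0,1]$, let
$$
I_0(f)=f(0)+f(1),\qquad I_2(f)=I_0(f)-2\int_0^1f(s)\,ds,\qquad I_4(f)=f'(1)-f'(0)-6I_2(f).
$$
For smooth $f$, integration by parts gives
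\begin{equation}
I_2(f)=\int_0^1f''(s)\,s(1-s)\,ds,\qquad I_4(f)=\frac12\int_0^1f^{(4)}(s)\,s^2(1-s)^2\,ds.
\label{parts}
\end{equation}
Lemma \ref{LemG} implies that $I_2(G_\eps)\leq o(1)$ and $I_4(G_\eps)\geq-o(1)$, and so
\begin{equation}
I_2(S)\geq\limsup_{\eps\downarrow0}I_2(C_\eps),\qquad I_4(S)\leq\liminf_{\eps\downarrow0}I_4(C_\eps).
\label{key}
\end{equation}
If $f\in\E$ then all even derivatives of $f$ are nonnegative, $(f'')^2\leq ff^{(4)}$ and $\int_0^1 f\leq I_0(f)/2$. By (\ref{parts}) and the Cauchy--Schwarz inequality,
\begin{equation}
I_4(f)\geq0,\qquad I_2(f)^2\leq I_0(f)I_4(f)\qquad\mbox{for } f\in\E.
\label{CS}
\end{equation}

Let us express $S$ through functions in $\E$. Summation by parts gives
\begin{equation}
W=\Lambda V(2\cosh h)^m,\quad\mbox{where}\quad
\Lambda=\prod_{a\leq D}\prod_{j=1}^r\Gamma_{a,j},\qquad V=\prod_{j=0}^{r-1}e^{-(m_{j+1}-m_j)U_j}.
\label{WLV}
\end{equation}
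By Lemma \ref{LemExp}, $V\in\C_{r-1}$. Its mass is $2^{-m}\leq 1$, and its characters do not depend on the types. Define
$$
h_B=\frac12\sum_{a\in B}J_a\theta_{a,r}+\frac12\sum_{a\notin B}J_a\theta_{a,r-1},\qquad
\Phi_k(s)=\e\,\Lambda V g_m(h)\cos(kmh_B).
$$
Note that $\Phi_0$ does not depend on $s$.

\begin{lemma}\label{LemS}
For all $k\geq 0$, $\Phi_k\in\E$ and $\Phi_k\leq1$. There exists $\Phi\in\E$ with $\Phi\leq3$ such that
\begin{equation}
m^2I_j(S)=I_j(\Phi)+\int_0^\infty I_j(\Phi_k)\,\nu(dk),\qquad j=2,4.
\label{Sdec}
\end{equation}
\end{lemma}
\textbf{Proof.} For an $\F_B$-measurable $f$, let
$$
[f]=\e\Bigl(Vf\prod_{a\leq D}\prod_{j=1}^{r-1}\Gamma_{a,j}\prod_{a\in B}\Gamma_{a,r}\Bigr),
$$
viewed as a function of $s$. If $f\in\C_r$ then, by (\ref{Poisson}), $[f]$ belongs to $\E$ and is bounded by the mass of $f$. Let $\A_B\,g=\e(g\prod_{a\notin B}\Gamma_{a,r}|\F_B)$. This operator acts one clause at a time and maps $\C_r$ into itself, and $[f\A_B\,g]=\e\Lambda Vfg$. As in (\ref{Aj}), $\A_Be^{\pm mh}=e^{\pm mh_B}$. Hence,
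$$
w:=\A_B(2\cosh h)^m=c-R,\quad\mbox{where}\quad c=2\cosh(mh_B),\quad R=\A_B\,g_m(h).
$$
Here $R\in\C_r$ has mass less than $1$, and continuous positive definite functions of $h_B$ are in $\C_r$. In particular, $\Phi_k=[R\cos(kmh_B)]$ has the stated properties.

We have $\log W_B=\log w+\sum_{a\in B}\log\Gamma_{a,r}-mU_{r-1}$ and $m^2S=\e W\log W_B$. Since $W$ does not depend on the types, $m^2S$ differs from $\e W\log w=[w\log w]$ by an affine function of $s$. Expanding $(1-R/c)\log(1-R/c)$,
$$
w\log w=\Bigl(\eta(mh_B)+\sum_{n\geq2}\frac{R^n}{n(n-1)c^{n-1}}\Bigr)+2mh_B\sinh(mh_B)-R-R\log c.
$$
By Lemma \ref{LemPD}, the expression in parentheses is in $\C_r$ and has mass at most $2\log2+1\leq3$. Let $\Phi$ be the result of applying $[\,\cdot\,]$ to it. The function $[h_B\sinh(mh_B)]=\e\Lambda Vh_B\sinh(mh)$ is affine, and $[R]=\Phi_0$ is constant. By (\ref{Levy}),
$$
-[R\log c]=-\Phi_0\log2+\int_0^\infty(\Phi_k-\Phi_0)\,\nu(dk).
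$$
Since $0\leq\Lambda Vg_m(h)\leq W$ and $|h_B|\leq\beta D$, the $C^1$ norm of $\Phi_k-\Phi_0$ is $O(\min(k^2,1))$ for fixed $\alpha$ and $\beta$. We may thus apply $I_2$ and $I_4$ under the integral. They vanish on affine functions, which proves (\ref{Sdec}).
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{Th2}.} Let $K=2$ and suppose that $r\geq1$ is terminal. By (\ref{key}) and Lemma \ref{LemC}, $I_2(S)>0$ and $I_4(S)\leq0$. By (\ref{Sdec}) and (\ref{CS}), the second inequality forces $I_4(\Phi)=0$ and $I_4(\Phi_k)=0$ for almost all $k$. Then $I_2(\Phi)=I_2(\Phi_k)=0$ as well, so $I_2(S)=0$, a contradiction. For the last claim, note that by (\ref{MPformula}) the smallest $r$ with $F=\PP_r$, if there is one, is terminal.
\qed

\medskip
For $K\geq3$ we need a quantitative version of this argument. The measure $\nu$ has infinite mass near zero, so small values of $k$ have to be treated separately.

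\begin{lemma}\label{LemSmall}
If $\beta\leq\beta_0$ and $0\leq k\leq1$ then $I_2(\Phi_k)\leq Lk^2m^3pA^2\Delta^2$.
\end{lemma}
\textbf{Proof.} Write $g_m(y)=\int e^{iuy}\mu(du)$. The measure $\mu$ is positive, and it has moments of all orders because $g_m$ is smooth. Decompose $V$ into characters $\prod_a\chi$. By (\ref{Poisson}), $\e\Lambda Vg_m(h)e^{ikmh_B}$ is a positive mixture, over $\chi$ and $u$, of functions $e^{\lambda s}$. In particular, it is real and equal to $\Phi_k(s)$. Dropping the clause index, the exponent is
$$
\lambda=\alpha K\,\e\Bigl(\chi\, e^{i(u+km)J\theta_{r-1}/2}\,\psi(d)\prod_{j=1}^{r-1}\Gamma_j\Bigr),
$$
where
$$
d=\theta_r-\theta_{r-1},\qquad \psi(d)=e^{(m+iuJ)d/2}\bigl(e^{ikmJd/2}-1\bigr).
$$
The factors other than $\psi(d)$ are $\F_{r-1}$-measurable, and $\prod_{j<r}\Gamma_j\leq e^{\beta/2}$ by summation by parts as in (\ref{W}). We have $\psi(0)=0$, $|\psi'(0)|\leq km$ and
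$$
|\psi''|\leq Lkm(m+|u|)(1+|u|)\quad\mbox{on } [-\beta_0,\beta_0].
$$
Since $\e(e^{md}|\F_{r-1})=1$, we also have $|\e(d|\F_{r-1})|\leq Lm\,\e(d^2|\F_{r-1})$. Finally, $e^{m\theta_{r-1}}$ is the conditional mean of $e^{m\theta_r}=(1-bz)^m$, and this is a function of $z$ with Lipschitz constant $mbe^\beta$, so
$$
\e d^2\leq\frac{e^{2\beta}}{m^2}\,\e\,\Var\bigl((1-bz)^m\big|\F_{r-1}\bigr)\leq e^{4\beta}b^2\Delta.
$$
By Taylor's formula, these bounds give
$$
\lambda^2\leq Lk^2m^2A^2\Delta^2\,(m^2+u^2)(1+u^2).
$$
For $f(s)=e^{\lambda s}$, (\ref{parts}) implies $I_2(f)\leq\lambda^2I_0(f)$. Therefore,
$$
I_2(\Phi_k)\leq Lk^2m^2A^2\Delta^2\,I_0(\tilde\Phi_k),
$$
where $\tilde\Phi_k$ is defined as $\Phi_k$, with $g_m$ replaced by
$$
\tilde g(y)=\int e^{iuy}(1+u^2)(m^2+u^2)\,\mu(du)=(1-\partial_y^2)(m^2-\partial_y^2)g_m(y).
$$
A direct computation shows that $(m^2-\partial_y^2)g_m=4m(1-m)(2\cosh y)^{m-2}$. Hence $|\tilde g(y)|\leq Lm(2\cosh y)^{m-2}$ and, by (\ref{WLV}), $\tilde\Phi_k\leq Lm\,\e W(2\cosh h)^{-2}=Lmp$.
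\qed

\section{Proof of Theorem \ref{Th1}}\label{SecProof}

Suppose that (\ref{region}) holds and that $r$ is terminal. We continue to write $m=m_r$, so that $m=0$ if $r=0$.

\medskip
\noindent
\emph{Step 1.} We first show that
\begin{equation}
m^2A\leq L.
\label{msmall}
\end{equation}
We may assume that $r\geq1$. By (\ref{key}), (\ref{parts}) and Lemma \ref{LemC},
$$
I_2(S)\geq A\Delta^2/L,\qquad I_4(S)\leq LA\Delta^4.
$$
For $0<\delta\leq1$, let $\Psi=\Phi+\int_\delta^\infty\Phi_k\,\nu(dk)$. All the exponents in (\ref{Poisson}) lie in $[-2\alpha K,2\alpha K]$, so $\Psi\in\E$. By Lemma \ref{LemS} and (\ref{Levy}), $I_0(\Psi)\leq8/\delta$. Since all the terms in (\ref{Sdec}) are nonnegative, $I_4(\Psi)\leq m^2I_4(S)$. Using (\ref{CS}) for $\Psi$ and Lemma \ref{LemSmall} for $k\leq\delta$, we obtain
$$
\frac{m^2A\Delta^2}{L}\leq m^2I_2(S)\leq L\Bigl(\frac{m^2A\Delta^4}{\delta}\Bigr)^{1/2}+L\delta m^3pA^2\Delta^2.
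$$
The factor $\Delta^2>0$ cancels, so it does not matter how small the last step is. Choose $\delta=c/(1+mpA)$, where $c=c(K,\beta_0)$ is so small that the last term is at most half of the left hand side. We get $m^2A\leq L(1+mpA)$. By Lemma \ref{LemEnt}, $mpA\leq LmA^{1/3}\leq L(m^2A)^{1/2}$, and (\ref{msmall}) follows.

\medskip
\noindent
\emph{Step 2.} Next, we show that (\ref{msmall}) prevents the density $W$ from being small:
\begin{equation}
\e W^{-4}\leq L.
\label{Wneg}
\end{equation}
This is trivial if $r=0$. Otherwise, by (\ref{W}) and convexity,
$$
W^{-4}\leq\sum_{j=0}^{r-1}\frac{m_{j+1}-m_j}{m}\,e^{4m(X_j-X)}.
$$
Given $\F_j$, the $D$ messages are independent, and changing one of them changes $X$ by at most $\beta$. With $\bar X=\e(X|\F_j)$, the bounded differences inequality gives $\e(e^{y(X-\bar X)}|\F_j)\leq e^{y^2\beta^2D/8}$ for all real $y$. Since all the parameters are at most $m$,
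$$
X_j\leq\frac1m\log\e\bigl(e^{mX}\big|\F_j\bigr)\leq\bar X+\frac{m\beta^2D}{8}.
$$
Using the same inequality with $y=-4m$, we get
$$
\e e^{4m(X_j-X)}\leq\e e^{3m^2\beta^2D}=\exp\bigl(\alpha K(e^{3m^2\beta^2}-1)\bigr)\leq e^{Lm^2A}\leq L,
$$
which proves (\ref{Wneg}).

\medskip
\noindent
\emph{Step 3.} Without the density $W$, the field $h$ is a symmetric compound Poisson variable with jumps bounded by $\beta/2$, so $\e\cos(kh)\geq\exp(-KAk^2/8)$. Differentiating (\ref{Levy}) twice and keeping only $k\leq A^{-1/2}$,
$$
\e(2\cosh h)^{-2}=\frac14\int_0^\infty k^2\,\e\cos(kh)\,\nu(dk)\geq\frac{1}{L\sqrt A}.
$$
On the other hand, by H\"older's inequality, (\ref{Wneg}) and Lemma \ref{LemEnt},
$$
\e(2\cosh h)^{-2}\leq\bigl(\e W(2\cosh h)^{-2}\bigr)^{4/5}\bigl(\e W^{-4}\bigr)^{1/5}\leq Lp^{4/5}\leq LA^{-8/15}.
$$
Together, these bounds give $A^{1/30}\leq L$, where $L$ does not depend on $r$. Hence no $r$ is terminal once $A=\alpha\beta^2$ exceeds a constant depending only on $K$ and $\beta_0$. The sequence $(\PP_r)$ is then strictly decreasing, and $F\leq\PP_{r+1}<\PP_r$ for all $r\geq0$.
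\qed

\end{document}
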